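\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm,fullpage}
\title{The congruence kernel of $\mathrm{SL}_2$ over a polynomial ring\\ in several variables over a finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\free}{\mathop{\ast}}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\epf}{\hfill$\Box$\medskip}
\begin{document}
\maketitle

\section*{Abstract}
Let $R=\mathbb{F}_q[t_1,\dots,t_d]$, where $d\geq 2$, and let $\Gamma$ be a subgroup of finite index in $\SL_2(R)$. We solve the {\it congruence subgroup problem} for $\Gamma$ by identifying its {\it congruence kernel} $C$ up to isomorphism. It is the free profinite product of a free profinite group of rank $2^{\aleph_0}$ and an explicit family of elementary abelian pro-$p$ groups, where $p$ is the characteristic of $R$. In particular $p$ alone determines $C$. The same kernel is obtained when $R$ is the coordinate ring of the complement of an irreducible ample divisor in any normal projective variety of dimension at least two over $\mathbb{F}_q$. The kernel for $d=1$, which was found by Zalesskii, is not isomorphic to $C$. We use an action on a tree to write a congruence subgroup of $\Gamma$ as a free product with infinitely many factors, and then decompose a normal subgroup of the profinite completion of such a product.\\

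\noindent{\it 2020 Mathematics Subject Classification}: 20H05, 20E18, 20E08, 20E06.

\section*{Introduction}

Let $R$ be a finitely generated commutative ring and let $\Gamma$ be a subgroup of $\SL_n(R)$. We call an ideal $\fq$ {\it cofinite} if $R/\fq$ is finite, and we put
$$\Gamma(\fq)=\{g\in\Gamma\mid g\equiv 1\ (\mathrm{mod}\ \fq)\}.$$
Let $\hat\Gamma$ be the profinite completion of $\Gamma$, and let $\overline\Gamma$ be its completion with respect to the subgroups $\Gamma(\fq)$, $\fq$ cofinite. The {\it congruence kernel} $C(\Gamma)$ is defined by the exact sequence
$$1\rightarrow C(\Gamma)\rightarrow\hat\Gamma\rightarrow\overline\Gamma\rightarrow 1.$$
It is trivial exactly when each subgroup of finite index contains some $\Gamma(\fq)$ with $\fq$ cofinite. In the form which goes back to Serre [S1], the {\it congruence subgroup problem} asks for the computation of $C(\Gamma)$.

For $n\geq 3$ the dimension of $R$ makes little qualitative difference. The congruence kernel of the elementary subgroup of $\SL_n(R)$ is central, by work of Kassabov and Nikolov [KN] and of A.~and I.~Rapinchuk [RR]. For $n=2$ the known computations concern rings of dimension one. Serre [S1] proved that, for a ring of $S$-integers $R$, the kernel $C(\SL_2(R))$ is finite precisely when $R$ has infinitely many units. Mel'nikov [Me] identified $C(\SL_2(\mathbb{Z}))$ with $\hat F_\omega$, the free profinite group of countably infinite rank. Zalesskii [Za] treated the coordinate ring of a smooth projective curve over $\mathbb{F}_q$ with one closed point removed, for instance $\mathbb{F}_q[t]$. There the kernel is a free profinite product of $\hat F_\omega$ and elementary abelian pro-$p$ groups. Mason, Premet, Sury and Zalesskii [MPSZ] extended this to all non-uniform arithmetic lattices of rank one in characteristic $p$.

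In higher dimension $\SL_2(R)$ is much less well understood. Cohn [Co] showed that $\SL_2(\mathbb{F}_q[t_1,t_2])$ is not generated by elementary matrices, and Wright [W] found an amalgam decomposition of $\mathrm{GL}_2$ over such rings. Grunewald, Mennicke and Vaserstein [GMV] constructed non-abelian free quotients of $\SL_2(\mathbb{F}_q[t_1,t_2])$, so its congruence kernel is infinite. As far as we know, the structure of this kernel has remained undetermined. We determine it here, for the following class of rings.

A {\it degree function} on a domain $R$ is a map $\deg:R\setminus\{0\}\rightarrow\{0,1,2,\dots\}$ with finite fibres such that
$$\deg(fg)=\deg f+\deg g,\qquad \deg(f+g)\leq\max(\deg f,\deg g).$$
(We put $\deg 0=-\infty$.) {\it Throughout, $R$ is a finitely generated normal domain of characteristic $p>0$ and Krull dimension at least $2$ which has a degree function, and $\Gamma$ is a subgroup of finite index in $\SL_2(R)$.}\\

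\noindent{\it Example.} Let $X$ be a normal projective variety over $\mathbb{F}_q$ of dimension at least $2$, and let $Y$ be an irreducible divisor supporting an ample divisor. The order of the pole along $Y$ is a degree function on the coordinate ring $R$ of $X\setminus Y$. A hyperplane in $\mathbb{P}^d$ gives $R=\mathbb{F}_q[t_1,\dots,t_d]$.\\

We write $\fc=2^{\aleph_0}$, $\hat F_\fc$ for the free profinite group of rank $\fc$, and $\amalg$ for the free profinite product.

\medskip
\noindent{\bf Theorem A.} {\it There is an isomorphism
$$C(\Gamma)\cong\hat F_\fc\amalg N_p,$$
where the profinite group $N_p$ depends only on $p$. It is a free profinite product of groups isomorphic to $(\mathbb{Z}/p\mathbb{Z})^{\fc}$, indexed by the space $\beta\mathbb{N}\times\{0,1\}^{\mathbb{N}}$.}
\medskip

Here $\beta\mathbb{N}$ is the Stone--\v Cech compactification of $\mathbb{N}=\{1,2,\dots\}$. The group $N_p$ is defined explicitly at the start of Section 3. Thus the kernel remembers neither the variety, nor its dimension, nor the field of constants. It does distinguish our rings from those of dimension one: the quotient of the kernel by the closed subgroup generated by torsion is $\hat F_\fc$ here and $\hat F_\omega$ in [Za].

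The first step in the proof is a description of the discrete groups.

\medskip
\noindent{\bf Theorem B.} {\it For all sufficiently small cofinite ideals $\fq$,
$$\Gamma(\fq)=F*\Big(\free_{i\in I}U_i\Big),$$
where $F$ is free of countably infinite rank, $I$ is countably infinite and each $U_i$ is a countably infinite elementary abelian $p$-group of unipotent matrices.}
\medskip

In particular all the groups $\SL_2(R)$ of a given characteristic in our class are abstractly commensurable. In dimension one there is a similar decomposition in which $I$ and the rank of $F$ are finite. (See [S2, II.2] and [MPSZ, Theorem 3.5].) When $I$ is infinite, the $U_i$ accumulate in $\hat\Gamma$ at further abelian subgroups, one for each non-principal ultrafilter on $I$, and these also contribute to $C(\Gamma)$. We handle them by means of the following purely group-theoretic result.

\medskip
\noindent{\bf Theorem C.} {\it Let $\Delta=F*(\free_{i\in I}U_i)$, where $F$ is free of countably infinite rank, $I$ is countable and each $U_i$ is a countably infinite elementary abelian $p$-group. Let $\Delta=\Delta_0\geq\Delta_1\geq\cdots$ be normal subgroups of finite index with trivial intersection, and put $I_n=\{i\in I\mid U_i\not\leq\Delta_n\}$. Suppose that, for every $n$,
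\begin{itemize}
\item[(a)] $I_m\setminus I_n$ is infinite for some $m$;
\item[(b)] $|U_i:U_i\cap\Delta_m|\rightarrow\infty$ as $m\rightarrow\infty$, uniformly for $i\in I_n$.
\end{itemize}
Then the kernel of $\hat\Delta\rightarrow\varprojlim\Delta/\Delta_n$ is isomorphic to $\hat F_\fc\amalg N_p$.}
\medskip

No information about $\overline\Gamma$, such as strong approximation, is required. We do need an action on a tree with finite vertex stabilizers, and for this reason our results do not cover $\SL_2(\mathbb{Z}[t])$. Homomorphisms of profinite groups are always assumed to be continuous.

\section{Stabilizers of cusps}

Let $k$ be the field of fractions of $R$. We extend $\deg$ to $k$ multiplicatively, so that $-\deg$ is a non-trivial discrete valuation. A {\it cusp} is a line $s$ in $k^2$. Let $\fn_s$ be the set of nilpotent matrices in $M_2(R)$ which annihilate $s$. This is a non-zero $R$-module in which all products vanish, so $1+\fn_s$ is a countably infinite elementary abelian $p$-group. Let $\fj(s)$ be the ideal generated by the entries of the matrices in $\fn_s$. It depends only on the $\SL_2(R)$-orbit of $s$.

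\begin{lem}\label{unip}
Let $\fq$ be a proper ideal.
\begin{itemize}
\item[(i)] The torsion elements of $\Gamma(\fq)$ are unipotent.
\item[(ii)] The stabilizer $\Gamma(\fq)_s$ of a cusp $s$ is $\Gamma(\fq)\cap(1+\fn_s)$.
\end{itemize}
\end{lem}
\pf (i) Let $g=1+X\in\Gamma(\fq)$ have finite order. Then $g^{p^n}=1+X^{p^n}\equiv 1$ modulo $\fq^{p^n}$. Since $g$ has finitely many powers and $\bigcap_n\fq^n=0$, we have $g^{p^n}=1$ for large $n$.

(ii) Let $g\in\Gamma(\fq)$ act on $s$ by the scalar $\lambda$. Replacing $g$ by $g^{-1}$ if necessary, we assume that $\deg\lambda\leq 0$. Choose $0\neq w\in s\cap R^2$. The vectors $g^jw=\lambda^jw$, $j\geq0$, lie in $R^2$ and have entries of bounded degree, so they are finite in number. Hence $\lambda$ is a root of unity and a power of $g$ is unipotent. Thus $g$ has finite order, and (i) gives $g\in 1+\fn_s$. The reverse inclusion is clear.\epf

The next lemma says that the images of these stabilizers in the congruence quotients grow uniformly.

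\begin{lem}\label{growth}
Let $\Delta$ have finite index in $\SL_2(R)$, let $\fa$ be a cofinite ideal and let $r\geq1$. There is a cofinite ideal $\fb\subseteq\fa$ such that, for every cusp $s$ with $\fj(s)\not\subseteq\fa$, the image of $\Delta\cap(1+\fn_s)$ in $\SL_2(R/\fb)$ has more than $r$ elements.
\end{lem}
\pf Put $e=|\SL_2(R):\Delta|$. For cofinite $\fb\subseteq\fa$, let $Z_\fb$ be the set of $f\in R/\fb$ such that $f\notin\fa/\fb$ and $|Rf|\leq re$. These finite sets form an inverse system. If none is empty, we obtain a non-zero element $f$ of
$$\varprojlim R/\fb=\prod_{\fm\ \mathrm{maximal}}\hat R_\fm$$
with $|Rf|\leq re$. This is impossible, because $R$ is infinite and each $\hat R_\fm$ is flat, hence torsion-free, over $R$. So $Z_\fb=\emptyset$ for some $\fb$.

If $\fj(s)\not\subseteq\fa$, some $X\in\fn_s$ has an entry outside $\fa$. Then $1+RX$ has more than $re$ elements modulo $\fb$. It remains to note that $\Delta\cap(1+\fn_s)$ has index at most $e$ in $1+\fn_s$.\epf

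Normality and the hypothesis on the dimension are used only in the following lemma.

\begin{lem}\label{cusps}
Let $\fa$ be a proper cofinite ideal. There are a cofinite ideal $\fa'$ and infinitely many $\SL_2(R)$-orbits of cusps $s$ such that $\fj(s)\subseteq\fa$ and $\fj(s)\not\subseteq\fa'$.
\end{lem}
\pf Choose $0\neq a\in\fa$. As $R$ is normal, the associated primes of $R/aR$ have height one. The primes containing $\fa$ are maximal and have height $\dim R\geq2$. By prime avoidance some $b\in\fa$ is a non-zero-divisor modulo $a$, and hence also modulo $a^2$. For $j\geq1$ let $s_j$ be the line spanned by $(a,b^j)^{\mathrm{tr}}$. The elements of $\fn_{s_j}$ have the form
$$f\begin{pmatrix}-ab^j&a^2\\-b^{2j}&ab^j\end{pmatrix}\qquad(f\in k).$$
From $(fa^2)b^{2j}=(fb^{2j})a^2\in a^2R$ we get $fa^2\in a^2R$, that is, $f\in R$. Therefore
$$\fj(s_j)=(a,b^j)^2\subseteq\fa.$$
The image of this ideal in $R/aR$ is generated by $b^{2j}$, and $b$ is neither a unit nor a zero-divisor there. So the ideals $\fj(s_j)$ are distinct, and the $s_j$ lie in distinct orbits. For $\fa'$ we take a power of $\fa$ which does not contain $a^2$.\epf

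\section{Congruence subgroups: discrete results}

The group $\SL_2(k)$ acts without inversion on the tree $\mathcal{T}$ of the valuation $-\deg$, and the vertex stabilizers are bounded [S2, II.1]. Since $R$ has only finitely many elements of each degree, the vertex stabilizers in $\Gamma$ are finite. In the next proof we contract the part of $\mathcal{T}$ on which the action is not free. This part was used by Serre [S2, II.2.9] in the case of curves.

\begin{lem}\label{freeprod}
Let $\fq$ be a proper cofinite ideal. There are representatives $s_i$ $(i\in I)$ for the $\Gamma(\fq)$-orbits of cusps, and a free group $F$, such that
$$\Gamma(\fq)=F*\Big(\free_{i\in I}\Gamma(\fq)_{s_i}\Big).$$
\end{lem}
\pf Let $\mathcal{T}_s$ be the union of the fixed subtrees of the non-trivial elements of $\Gamma(\fq)_s$. By Lemma \ref{unip}(ii) such elements exist, and any two of them generate a finite group, which fixes a vertex. Hence $\mathcal{T}_s$ is a non-empty subtree.

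By Lemma \ref{unip}(i) the stabilizer in $\Gamma(\fq)$ of a vertex is a finite $p$-group, so it fixes a non-zero vector of $k^2$. A non-trivial unipotent matrix fixes just one line. It follows that the $\mathcal{T}_s$ are pairwise disjoint, and that the vertices and edges outside them have trivial stabilizers. Also $g\mathcal{T}_s=\mathcal{T}_{gs}$ for $g\in\Gamma(\fq)$.

Contract each $\mathcal{T}_s$ to a point. We obtain a tree on which $\Gamma(\fq)$ acts with trivial edge stabilizers, the non-trivial vertex stabilizers being the groups $\Gamma(\fq)_s$. Now apply [S2, I.5.4, Theorem 13].\epf

The following is Theorem B.

\begin{thm}\label{thmB}
There is a proper cofinite ideal $\fq_0$ such that, for every cofinite $\fq\subseteq\fq_0$, both $I$ and the rank of $F$ in Lemma \ref{freeprod} are countably infinite.
\end{thm}
\pf The group $\Gamma$ is countable, and $I$ is infinite by Lemma \ref{cusps}. Fix a maximal ideal $\fm$ and write $\Gamma(\fm)=F'*(\free_jU'_j)$ as in Lemma \ref{freeprod}. By Lemmas \ref{cusps} and \ref{growth} there is a cofinite $\fq_0\subseteq\fm$ such that $U'_j\not\leq\Gamma(\fq_0)$ for infinitely many $j$. Let $\fq\subseteq\fq_0$ be cofinite.

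Regard $\Gamma(\fm)$ as the fundamental group of a star of groups, with $F'$ at the centre, the $U'_j$ at the other vertices, and trivial edge groups. Let $X$ be the quotient of its Bass--Serre tree by the normal subgroup $\Gamma(\fq)$. The graph $X$ is connected, it has finitely many vertices over the centre, and every edge meets one of them. A vertex over that of $U'_j$ has valency $|U'_j:U'_j\cap\Gamma(\fq)|$, which is at least $2$ for infinitely many $j$. Hence $\pi_1(X)$ is free of infinite rank. It is a torsion-free quotient of $\Gamma(\fq)$, and therefore a quotient of $F$.\epf

Fix such a $\fq$. Since $R$ has countably many ideals, there is a chain $\fq=\fa_0\supseteq\fa_1\supseteq\cdots$ of cofinite ideals such that every cofinite ideal contains some $\fa_n$.

\begin{lem}\label{hyp}
The groups $\Delta_n=\Gamma(\fa_n)$ and $U_i=\Gamma(\fq)_{s_i}$ satisfy the hypotheses of Theorem C.
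\end{lem}
\pf Only (a) and (b) remain to be checked. By Lemma \ref{cusps} there are a cofinite ideal $\fa'$ and infinitely many $i$ with $\fj(s_i)\subseteq\fa_n$ and $\fj(s_i)\not\subseteq\fa'$. These $i$ lie outside $I_n$. By Lemma \ref{growth}, applied to $\fa'$, they all lie in a single $I_m$. This proves (a). If $i\in I_n$, then $\fj(s_i)\not\subseteq\fa_n$, so (b) follows from Lemma \ref{growth} applied to $\fa_n$.\epf

\section{The congruence kernels of the unipotent groups}

We begin by defining $N_p$. Let $V$ be the $\mathbb{F}_p$-space with basis $e_1,e_2,\dots$, and let $V^{(n)}$ be the span of the $e_j$ with $j>n$. Put
$$J=\mathbb{N}\times\mathbb{N},\qquad J_n=\{1,\dots,n\}\times\mathbb{N},\qquad H=\free_{i\in J}V_i,$$
where each $V_i$ is a copy of $V$. Let $\beta J\cong\beta\mathbb{N}$ be the profinite space of ultrafilters on $J$.

Suppose that we are given subgroups $A_i\leq V_i$ $(i\in J)$ and a point $x\in\beta J$. In each finite quotient of $H$, the image of $A_i$ is the same for all $i$ in some member of $x$. These images form a surjective inverse system. We denote its limit, a closed subgroup of $\hat H$, by $\lim_xA_i$. The image of $\lim_xA_i$ in a given finite quotient is a locally constant function of $x$. It follows that $\{(x,u)\mid u\in\lim_xA_i\}$ is the closure of $\bigcup_i\{i\}\times A_i$ in $\beta J\times\hat H$.

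\medskip
\noindent{\bf Definition.} Put $V_{i,n}=V_i^{(n)}$ if $i\in J_n$, and $V_{i,n}=V_i$ otherwise. For $x\in\beta J$ let
$$\hat V_x=\lim\nolimits_xV_i,\qquad W_x=\bigcap_n\lim\nolimits_xV_{i,n}.$$
Let $\mathcal{V}=\{(x,u)\mid u\in\hat V_x\}$ and $\mathcal{W}=\{(x,u)\mid u\in W_x\}$, which are closed in $\beta J\times\hat H$, and let $\Omega=\{0,1\}^{\mathbb{N}}$. Then $N_p$ is the free profinite product of the sheaf of groups
$$\mathcal{W}\times\Omega\rightarrow\beta J\times\Omega.$$

This means that homomorphisms from $N_p$ to a profinite group $E$ correspond to continuous maps $\mathcal{W}\times\Omega\rightarrow E$ which are homomorphisms on each fibre. The fibres embed in $N_p$ and generate it. (See [R, Chapter 5].) The spaces $\beta J$ and $\hat H$ have at most $\fc$ clopen subsets, so $N_p$ has weight at most $\fc$.

\begin{lem}\label{stalk}
For every $x\in\beta J$ we have $W_x\cong(\mathbb{Z}/p\mathbb{Z})^\fc$.
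\end{lem}
\pf The group $\hat V_x$ is abelian of exponent $p$ and weight at most $\fc$. The homomorphism $H\rightarrow V$ which is the identity on each factor maps $\hat V_x$ onto the profinite completion of $V$. So the Pontryagin dual of $\hat V_x$ has dimension $\fc$. Since $\lim_xV_{i,n}$ has index at most $p^n$ in $\hat V_x$, the dual of $\hat V_x/W_x$ is countable. Hence the dual of $W_x$ has dimension $\fc$.\epf

From here until the end of the proof of Theorem \ref{thmC} we adopt the notation and hypotheses of Theorem C. We put
$$G=\hat\Delta,\qquad K=\varprojlim\Delta/\Delta_n,\qquad C=\ker(G\rightarrow K),\qquad K_n=\ker(K\rightarrow\Delta/\Delta_n).$$
The group $G$ acts on $K$ by left translation.

\begin{lem}\label{standard}
We can identify $I$ with $J$, and each $U_i$ with $V_i$, so that
$$C\cap\hat V_x=W_x\qquad(x\in\beta J).$$
\end{lem}
\pf The $I_n$ increase, $I_0=\emptyset$ and $\bigcup_nI_n=I$. By (a) we may pass to a subsequence of the $\Delta_n$ for which every $I_n\setminus I_{n-1}$ is infinite. We then identify $I$ with $J$ so that $I_n=J_n$.

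Fix $i$. Refine the chain $(U_i\cap\Delta_n)_n$ to a chain $U_i=U^0>U^1>\cdots$ in which $U^j$ has codimension $j$. Its intersection is trivial. Say that the elements of $U^{j-1}\setminus U^j$ have {\it height} $j$. We claim that $U_i$ has a basis $e_1,e_2,\dots$ with $e_j$ of height $j$. Suppose that finitely many of the $e_j$ have been chosen, and let $u$ lie outside their span. As long as $u$ has the height of a chosen $e_j$, we can raise its height by subtracting a multiple of $e_j$. After finitely many steps we reach a vector of a new height, and we adjoin it. We do this for each element of $U_i$ in turn, and between steps we choose a vector of the least height not yet represented. The resulting vectors span $U_i$, and they are independent as their heights are distinct.

This basis identifies $U_i$ with $V_i$ so that
$$U_i\cap\Delta_n=V_i^{(r)},\qquad\mbox{where }p^r=|U_i:U_i\cap\Delta_n|.$$
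Fix $n$. By (b) there is an $m$ with $U_i\cap\Delta_m\leq V_{i,n}$ for all $i$. Conversely, if $m\geq n$ and $p^m\geq|\Delta:\Delta_n|$, then $V_{i,m}\leq U_i\cap\Delta_n$ for all $i$. Hence
$$W_x=\bigcap_n\lim\nolimits_x(U_i\cap\Delta_n).$$
Finally $\lim_x(U_i\cap\Delta_n)=\hat V_x\cap\hat\Delta_n$, as one sees in each finite quotient of $H$ whose kernel lies in $\Delta_n$, and $C=\bigcap_n\hat\Delta_n$.\epf

We make these identifications, so that $\Delta=F*H$ and $G=\hat F\amalg\hat H$. Let $\overline V_x$ be the image of $\hat V_x$ in $K$. We shall need representatives for the orbits of $\overline V_x$ on $K$ which vary continuously with $x$.

\begin{lem}\label{transversal}
There is a closed subset $T$ of $\beta J\times K$ such that
\begin{itemize}
\item[(i)] for each $x$, the set $T_x=\{y\mid(x,y)\in T\}$ meets every coset $\overline V_xy$ in exactly one point;
\item[(ii)] there is a homeomorphism $T\cong\beta J\times\Omega$ commuting with the projections to $\beta J$.
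\end{itemize}
\end{lem}
\pf Order each finite set $K/K_n$ totally, in such a way that the projections $K/K_{n+1}\rightarrow K/K_n$ are weakly increasing. Let $T$ consist of the pairs $(x,y)$ such that, for every $n$, the image of $y$ in $K/K_n$ is the least element of its $\overline V_x$-orbit. For each $n$ this is a clopen condition, so $T$ is closed. The least element of an orbit in $K/K_{n+1}$ projects to the least element of an orbit in $K/K_n$, which gives (i).

For fixed $x$, the sets $\overline V_x\backslash K/K_n$, $n\geq0$, are the levels of a rooted tree whose space of ends is $T_x$. The children of each vertex are ordered by their least elements. Since $K$ acts transitively on each level from the right, vertices of the same level have equally many children. The index of $\overline V_x$ in $K$ is infinite, because $\overline V_x$ has exponent $p$ and $K$ contains $F$. So branching occurs at infinitely many levels.

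At a vertex with $m$ children, label the outgoing edges, in order, by the binary words
$$0,\ 10,\ \dots,\ 1^{m-2}0,\ 1^{m-1},$$
using the empty word if $m=1$. Every infinite binary sequence begins with exactly one of these words. Hence reading the labels along an end gives a bijection $T_x\rightarrow\Omega$. The first $n$ levels of the labelled tree depend only on the image of $\overline V_x$ in $K/K_n$, which is locally constant in $x$. So the resulting bijection $T\rightarrow\beta J\times\Omega$ is continuous, and by compactness it is a homeomorphism.\epf

By (ii), $N_p$ is the free profinite product of the sheaf
$$\mathcal{N}=\{(x,u,y)\mid(x,y)\in T,\ u\in W_x\}\subseteq\mathcal{V}\times K$$
over $T$.

\section{Congruence subgroups: profinite results}

\begin{lem}\label{dense}
The factor $F$ in $\Delta=F*H$ can be chosen to be dense in $K$.
\end{lem}
\pf Fix a basis of $F$ and enumerate the pairs $(h,n)\in H\times\mathbb{N}$. For each pair in turn, choose two basis elements $f,f'$, not used before, which are congruent modulo $\Delta_n$, and replace $f$ by $hf$. Together these replacements define an automorphism of $\Delta$ which fixes $H$. The image of $F$ contains the elements $hff'^{-1}\in h\Delta_n$. Its closure in $K$ therefore contains $H$, and so equals $K$.\epf

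We choose $F$ in this way, and fix a continuous section $\sigma:K\rightarrow\hat F$ of the epimorphism $\hat F\rightarrow K$ with $\sigma(1)=1$ [RZ, Section 2.2]. If $L$ is a closed subgroup of $G$ and $E$ is a profinite group, a {\it cocycle} of $L$ is a continuous map $z:L\times K\rightarrow E$ satisfying
$$z(gh,y)=z(g,hy)\,z(h,y).$$
The formula
$$z_0(g,y)=\sigma(gy)^{-1}g\,\sigma(y)$$
defines a cocycle $z_0:G\times K\rightarrow C$, with $z_0(g,1)=g$ for $g\in C$. Let $D$ be the closed subgroup of $C$ generated by $z_0(\hat H\times K)$, and put $C_F=C\cap\hat F$.

If $E$ is finite, then by compactness $z(g,y)$ depends on $y$ only modulo some $K_n$. Cocycles with this property correspond to continuous actions
$$g\cdot(y,e)=(gy,\,z(g,y)e)$$
of $L$ on the finite set $K/K_n\times E$ which lift the action on $K/K_n$ and commute with right multiplication by $E$. Actions of the factors of a free product extend to the product, and thence to its profinite completion. We conclude that, for finite $E$,
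\begin{itemize}
\item[(A)] a cocycle of $\hat F$ and a cocycle of $\hat H$ have a common extension to $G$;
\item[(B)] if $z:\mathcal{V}\times K\rightarrow E$ is continuous and restricts to a cocycle of each $\hat V_x$, then there is a cocycle $z'$ of $\hat H$ with $z(x,u,y)=z'(u,y)$.
\end{itemize}
In (B) the equation holds by construction for $x=i\in J$ and $u\in V_i$, and in general by density. This is a form of the wreath product method for Kurosh's theorem; compare [RS].

\begin{lem}\label{kurosh}
\begin{itemize}
\item[(i)] Every cocycle of $\hat H$ with values in a finite group $E$ has the form $\delta\circ z_0$, for some homomorphism $\delta:D\rightarrow E$.
\item[(ii)] $C=C_F\amalg D$.
\item[(iii)] $C_F\cong\hat F_\fc$.
\end{itemize}
\end{lem}
\pf Let $\varphi:C_F\rightarrow E$ be a homomorphism and $z$ a cocycle of $\hat H$ with values in $E$. Since $z_0(\hat F\times K)\subseteq C_F$, (A) provides a cocycle $z'$ of $G$ which equals $\varphi\circ z_0$ on $\hat F$ and $z$ on $\hat H$. Then $\psi(g)=z'(g,1)$ is a homomorphism $C\rightarrow E$ extending $\varphi$. For $y\in K$ we have $z'(\sigma(y),1)=\varphi(z_0(\sigma(y),1))=1$, and so
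$$\psi(z_0(g,y))=z'(\sigma(gy),1)^{-1}\,z'(g,y)\,z'(\sigma(y),1)=z'(g,y).$$
This proves (i). Taking $z=\delta\circ z_0$, we also see that any two homomorphisms $\varphi:C_F\rightarrow E$ and $\delta:D\rightarrow E$ have a common extension to $C$. By the cocycle identity all values of $z_0$ lie in the closed subgroup generated by $C_F$ and $D$, so this subgroup is $C$. This proves (ii).

The group $\hat F$ is free on the profinite space $\beta\mathbb{N}$. It is therefore free on a set converging to $1$ of cardinality $\fc$ [RZ, Section 3.5]. By a theorem of Mel'nikov, a closed normal subgroup of a free profinite group of uncountable rank $\kappa$ is free of rank $\kappa$ whenever the quotient has weight less than $\kappa$ [RZ, Section 8.4]. Since $\hat F/C_F\cong K$ is countably based, (iii) follows.\epf

By Lemma \ref{standard}, $W_x$ acts trivially on $K$. So the continuous map
$$\mathcal{N}\rightarrow D,\qquad(x,u,y)\mapsto z_0(u,y)=\sigma(y)^{-1}u\,\sigma(y)$$
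is a homomorphism on each fibre, and it induces a homomorphism $\iota:N_p\rightarrow D$. The next lemma is a strict form of relative projectivity, in the sense of Haran [H]: the lifting is prescribed on $N_p$ exactly, and not just up to conjugacy on each factor.

\begin{lem}\label{lift}
Let $\theta:E\rightarrow Q$ be an epimorphism of finite groups. Let $\alpha:D\rightarrow Q$ and $\nu:N_p\rightarrow E$ be homomorphisms with $\theta\nu=\alpha\iota$. Then there is a homomorphism $\delta:D\rightarrow E$ with $\theta\delta=\alpha$ and $\delta\iota=\nu$.
\end{lem}
\pf We regard $\nu$ as a map on $\mathcal{N}$. We look for a continuous map $z:\mathcal{V}\times K\rightarrow E$ such that, for every $x$,
\begin{align}
z(x,uu',y)&=z(x,u,u'y)\,z(x,u',y)&&(u,u'\in\hat V_x,\ y\in K),\\
\theta(z(x,u,y))&=\alpha(z_0(u,y))&&(u\in\hat V_x,\ y\in K),\\
z(x,u,y)&=\nu(x,u,y)&&(u\in W_x,\ y\in T_x).
\end{align}

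First fix $x$. By Lemma \ref{transversal}(i), multiplication $\overline V_x\times T_x\rightarrow K$ is a homeomorphism. Using a continuous section of $\hat V_x\rightarrow\overline V_x$ which sends $1$ to $1$, we get continuous maps $t:K\rightarrow T_x$ and $\tau:K\rightarrow\hat V_x$ such that $y=\tau(y)t(y)$, and $\tau=1$ on $T_x$. For $u\in\hat V_x$ we have $t(uy)=t(y)$. Hence
$$w(u,y)=\tau(uy)^{-1}u\,\tau(y)$$
fixes $t(y)$, and so lies in $C\cap\hat V_x=W_x$. Clearly $w$ is a cocycle of $\hat V_x$. Choose a set-theoretic section of $\theta$ which sends $1$ to $1$, and let $a(y)\in E$ be its value at $\alpha(z_0(\tau(y),t(y)))$. Put
$$z(x,u,y)=a(uy)\;\nu(x,w(u,y),t(y))\;a(y)^{-1}.$$
This is continuous in $(u,y)$ and satisfies (1). Equation (2) follows from the cocycle identity for $z_0$, applied to $u=\tau(uy)w(u,y)\tau(y)^{-1}$, together with $\theta\nu=\alpha\iota$. Equation (3) holds because $\tau$ and $a$ are trivial on $T_x$.

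The map just defined on the closed subset $\{x\}\times\hat V_x\times K$ is locally constant. So it extends to a locally constant map on the profinite space $\mathcal{V}\times K$. For this extension, the arguments at which one of (1)--(3) fails form compact sets, whose projections to $\beta J$ do not contain $x$. Hence (1)--(3) hold over a clopen neighbourhood of $x$. Finitely many such neighbourhoods cover $\beta J$. We shrink them to a clopen partition and combine the corresponding maps, which gives the required $z$.

By (B) and Lemma \ref{kurosh}(i) there is a homomorphism $\delta:D\rightarrow E$ with $z(x,u,y)=\delta(z_0(u,y))$. By (3), $\delta\iota=\nu$. By (2), the cocycles $\theta\delta\circ z_0$ and $\alpha\circ z_0$ agree on each $V_i$, and hence on $\hat H$. Therefore $\theta\delta=\alpha$.\epf

We do not need to know $D$ more precisely, since the free factor $\hat F_\fc$ absorbs the difference between $D$ and $N_p$. The proof is a relative version of the back-and-forth argument by which Iwasawa, Mel'nikov and Chatzidakis characterized free profinite groups. (See [RZ, Section 3.5].)

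\begin{lem}\label{absorb}
$\hat F_\fc\amalg D\cong\hat F_\fc\amalg N_p$.
\end{lem}
\pf Put $G_1=\hat F_\fc\amalg D$ and $G_2=\hat F_\fc\amalg N_p$. Let $\iota_1:N_p\rightarrow G_1$ be induced by $\iota$, and let $\iota_2:N_p\rightarrow G_2$ be the inclusion. Since $\Delta$ is countable, $D$ has weight at most $\fc$. So $G_1$ and $G_2$ have weight $\fc$.

\medskip
\noindent{\bf Step 1.} {\it Let $j\in\{1,2\}$, and let $\alpha:G_j\rightarrow Q$ be an epimorphism onto a profinite group of weight less than $\fc$. Let $\theta:E\rightarrow Q$ be an epimorphism with finite kernel $A$, and let $\nu:N_p\rightarrow E$ satisfy $\theta\nu=\alpha\iota_j$. Then there is an epimorphism $\psi:G_j\rightarrow E$ with $\theta\psi=\alpha$ and $\psi\iota_j=\nu$.}

\medskip
Choose an open normal subgroup $M$ of $E$ with $M\cap A=1$, and put $E'=E/M$, $Q'=Q/\theta(M)$. Then $E=Q\times_{Q'}E'$. Let $\alpha':G_j\rightarrow Q'$ and $\nu':N_p\rightarrow E'$ be the induced maps. We construct a lifting $\psi':G_j\rightarrow E'$ of $\alpha'$ with $\psi'\iota_j=\nu'$. On the second free factor it is given by Lemma \ref{lift} if $j=1$, and by $\nu'$ if $j=2$.

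Let $B$ be a basis of $\hat F_\fc$ converging to $1$. Each open normal subgroup of $Q$ contains $\alpha(b)$ for all but finitely many $b\in B$. So fewer than $\fc$ elements of $B$ lie outside $\ker\alpha$. Choose $|A|$ elements of $B\cap\ker\alpha$ and let $\psi'$ map them onto the image of $A$ in $E'$. For every other $b\in B$ let $\psi'(b)$ be a lifting of $\alpha'(b)$, chosen to be $1$ when $\alpha'(b)=1$. This defines $\psi'$ on $\hat F_\fc$. The homomorphism $\psi=(\alpha,\psi')$ satisfies both equations. Its image contains $A$ and maps onto $Q$, so it is surjective.

\medskip
\noindent{\bf Step 2.} List the open normal subgroups of $G_1$ and of $G_2$ together as $M_\xi$, where $\xi$ runs over the ordinals less than $\fc$. We construct an inverse system $(Q_\xi)_{\xi<\fc}$ and compatible epimorphisms $\alpha_j^\xi:G_j\rightarrow Q_\xi$ such that
$$\alpha_1^\xi\iota_1=\alpha_2^\xi\iota_2$$
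and $Q_\xi$ has weight at most $\max(|\xi|,\aleph_0)<\fc$. We start with $Q_0=1$ and take inverse limits at limit ordinals. If $M_\xi\leq G_1$, let $\alpha_1^{\xi+1}$ be the natural map onto
$$Q_{\xi+1}=G_1/(M_\xi\cap\ker\alpha_1^\xi).$$
The kernel of $Q_{\xi+1}\rightarrow Q_\xi$ is finite, so Step 1, with $j=2$ and $\nu=\alpha_1^{\xi+1}\iota_1$, provides $\alpha_2^{\xi+1}$. If $M_\xi\leq G_2$, we exchange the roles of the two groups.

Each of the induced maps $G_j\rightarrow\varprojlim Q_\xi$ is surjective, and its kernel lies in every open normal subgroup of $G_j$. Hence both are isomorphisms.\epf

Theorems C and A now follow.

\begin{thm}\label{thmC}
Under the hypotheses of Theorem C, $\ C\cong\hat F_\fc\amalg N_p$.
\end{thm}
\pf By Lemma \ref{kurosh} we have $C\cong\hat F_\fc\amalg D$. Apply Lemma \ref{absorb}.\epf

\begin{thm}\label{thmA}
Let $R$ be a finitely generated normal domain of characteristic $p>0$ and Krull dimension at least $2$ which has a degree function. If $\Gamma$ has finite index in $\SL_2(R)$, then
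$$C(\Gamma)\cong\hat F_\fc\amalg N_p,$$
and $N_p$ is a free profinite product of groups isomorphic to $(\mathbb{Z}/p\mathbb{Z})^\fc$.
\end{thm}
\pf Choose $\fq$ and the $\fa_n$ as in Lemma \ref{hyp}, and put $\Delta=\Gamma(\fq)$. Then $\hat\Delta$ is an open subgroup of $\hat\Gamma$ containing $C(\Gamma)$, and $C(\Gamma)$ is the kernel of $\hat\Delta\rightarrow\varprojlim\Delta/\Gamma(\fa_n)$. The isomorphism follows from Lemma \ref{hyp} and Theorem \ref{thmC}. The factors of $N_p$ are described by Lemma \ref{stalk}.\epf

\begin{cor}
Every open subgroup of $C(\SL_2(R))$ is isomorphic to $C(\SL_2(R))$.
\end{cor}
\pf Such a subgroup is the intersection of $C(\SL_2(R))$ with an open subgroup of the profinite completion of $\SL_2(R)$. It is therefore $C(\Gamma)$ for some $\Gamma$ of finite index, and Theorem \ref{thmA} applies.\epf

\begin{thebibliography}{MPSZ}
\bibitem[Co]{Co} P. M. Cohn, On the structure of the $\mathrm{GL}_2$ of a ring, Publ. Math. IH\'ES 30 (1966), 5--53.
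\bibitem[GMV]{GMV} F. Grunewald, J. Mennicke and L. Vaserstein, On the groups $\SL_2(\mathbb{Z}[x])$ and $\SL_2(k[x,y])$, Israel J. Math. 86 (1994), 157--193.
\bibitem[H]{H} D. Haran, On closed subgroups of free products of profinite groups, Proc. London Math. Soc. (3) 55 (1987), 266--298.
\bibitem[KN]{KN} M. Kassabov and N. Nikolov, Universal lattices and property $\tau$, Invent. Math. 165 (2006), 209--224.
\bibitem[MPSZ]{MPSZ} A. W. Mason, A. Premet, B. Sury and P. A. Zalesskii, The congruence kernel of an arithmetic lattice in a rank one algebraic group over a local field, J. Reine Angew. Math. 623 (2008), 43--72.
\bibitem[Me]{Me} O. V. Mel'nikov, The congruence kernel of the group $\SL_2(\mathbb{Z})$, Soviet Math. Dokl. 17 (1976), 867--870.
\bibitem[RR]{RR} A. S. Rapinchuk and I. A. Rapinchuk, Centrality of the congruence kernel for elementary subgroups of Chevalley groups of rank $>1$ over noetherian rings, Proc. Amer. Math. Soc. 139 (2011), 3099--3113.
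\bibitem[R]{R} L. Ribes, {\it Profinite Graphs and Groups}, Springer, 2017.
\bibitem[RS]{RS} L. Ribes and B. Steinberg, A wreath product approach to classical subgroup theorems, Enseign. Math. (2) 56 (2010), 49--72.
\bibitem[RZ]{RZ} L. Ribes and P. A. Zalesskii, {\it Profinite Groups}, second edition, Springer, 2010.
\bibitem[S1]{S1} J.-P. Serre, Le probl\`eme des groupes de congruence pour $\SL_2$, Ann. of Math. 92 (1970), 489--527.
\bibitem[S2]{S2} J.-P. Serre, {\it Trees}, Springer, 1980.
\bibitem[W]{W} D. Wright, The amalgamated free product structure of $\mathrm{GL}_2(k[X_1,\dots,X_n])$ and the weak Jacobian theorem for two variables, J. Pure Appl. Algebra 12 (1978), 235--251.
\bibitem[Za]{Za} P. A. Zalesskii, Normal subgroups of free constructions of profinite groups and the congruence kernel in the case of positive characteristic, Izv. Math. 59 (1995), 499--516.
\end{thebibliography}
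\end{document}
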